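\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newcommand{\disj}{\text{\textsc{Disj}}}
\newcommand{\AND}{\text{\textsc{And}}}
\newcommand{\QCC}{\mathrm{QCC}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\newcommand{\rg}[1]{\mathsf{#1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MI}{I}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Nearly Tight Bounds for Quantum Set Disjointness\\ in the Message Passing Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $k$ players hold subsets of $[n]$ and must decide, by communicating over private channels, whether the sets have a common element. Classically this takes $\Theta(nk)$ bits. With quantum messages, $O(k\sqrt n)$ qubits suffice. Le Gall and Suruga proved that this is optimal when the pattern of communication is fixed in advance, and left open whether it is optimal in general.

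We show that it is not, and that the quantum communication complexity of the problem is
\[
\widetilde\Theta\big(\sqrt{nk}+k\,n^{1/4}\big).
\]
The lower bound has no logarithmic loss and allows arbitrary prior entanglement. It rests on a quantum version of the switched information cost of Braverman, Ellen, Oshman, Pitassi and Vaikuntanathan. The upper bound runs many quantum searches that share each pass over the players.
\end{abstract}

\section{Introduction}

A distributed algorithm can save communication by deciding, as it runs, which machines are worth talking to. Lower bounds in the \emph{message-passing model} have to account for this freedom, and this is what makes them harder than two-party bounds. A basic test case is Set Disjointness, $\disj_{n,k}$, where $k$ players hold sets $X^1,\ldots,X^k\subseteq[n]$ and ask whether $\bigcap_i X^i$ is empty. Braverman, Ellen, Oshman, Pitassi and Vaikuntanathan~\cite{BEOPV} proved that classical protocols need $\Omega(nk)$ bits, which is $k$ times the two-party cost.

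With quantum messages the two-party cost is $\Theta(\sqrt n)$~\cite{BCW,AA,Raz}. Le Gall and Suruga~\cite{LS} gave a $k$-party protocol with $O(k\sqrt n)$ qubits, and identified the tightness of this bound as an important open problem in quantum distributed computing. They proved tightness for \emph{oblivious} protocols, in which the number of qubits on each channel in each round is independent of the inputs and of all measurement outcomes.

In this paper we settle the general problem up to logarithmic factors. We work in the coordinator model, where the coordinator may use anything it has measured to choose the next player to contact. Write $\QCC$ for bounded-error quantum communication complexity in this model.

\begin{theorem}\label{thm:main}
For all $n\ge1$ and $k\ge2$,
\[
\Omega\big(\sqrt{nk}+kn^{1/4}\big)\;\le\;\QCC(\disj_{n,k})\;\le\;\big(\sqrt{nk}+kn^{1/4}\big)\cdot O\big(\mathrm{polylog}(nk)\big).
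\]
The lower bound holds with arbitrary prior entanglement. The protocol uses none.
\end{theorem}

So the quantum cost is not $k$ times the two-party cost. The cost per player falls as $\sqrt{n/k}$ until $k=\sqrt n$, and then stays at $n^{1/4}$. Adaptive protocols beat oblivious ones by a factor of $\widetilde\Theta(\min\{\sqrt k,n^{1/4}\})$. The protocol also works without a coordinator, since player~1 can take that role.

\paragraph{Information complexity and communication complexity.}
The direct-sum approach to disjointness is due to Bar-Yossef, Jayram, Kumar and Sivakumar~\cite{BJKS}. Our starting point is its message-passing form in~\cite{BEOPV}, from which we take three ideas:
\begin{itemize}
\item the input distribution has an easy and a hard mode, selected by a hidden switch, and one charges both what a player reveals and what it learns about the switch;
\item the direct sum treats the coordinates on the two sides of the embedded one differently;
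\item two inputs with one zero each are compared through the input that has both zeros.
\end{itemize}

For two quantum parties, Jain, Radhakrishnan and Sen~\cite{JRS} used a cut-and-paste argument to prove an $\Omega(n/r^2)$ bound for $r$ rounds. Braverman et al.~\cite{BGKMT} improved this to $\widetilde\Omega(n/r)$ using Touchette's quantum information cost~\cite{Tou}, whose chain rule we also use. Recently Yao and Zhou~\cite{YZ} obtained $\Omega(n/r)$ by a direct argument. They write relative entropy as an integral of quadratic optimization problems, following Petz~\cite{Petz} (see also~\cite{CV}), and bound the distance between optimizers by conditional mutual information. Lemma~\ref{lem:local} uses the same device. Our addition is to turn the optimizers into bounded local operators, which can be composed across players.

The term $\sqrt{nk}$ in the lower bound is a routine use of symmetrization~\cite{PVZ} and Razborov's theorem~\cite{Raz}. The new parts of Theorem~\ref{thm:main} are the term $kn^{1/4}$ and the protocol.

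\paragraph{Connection to quantum query algorithms.}
Our protocol only queries bits $X^i_j$, with $i$ classical and $j$ in superposition. If $i$ may also be in superposition, as in the quantum routing model of~\cite{DMP}, then $O(\sqrt{nk})$ queries suffice~\cite{HMW}. Theorem~\ref{thm:main} shows that classical routing matches this up to $k=\sqrt n$, and is polynomially worse for $k\ge n^{1/2+\epsilon}$. The protocol keeps a state that it uses repeatedly without consuming it, like the catalysts of Belovs, Jeffery and Yolcu~\cite{BY,BJY}. This state comes from the classical Fourier factorization of the greater-than matrix~\cite{Mat}. The analysis of a single search is a variant of the effective spectral gap argument~\cite{LMRSS}.

\paragraph{Organization of the Paper.}
Section~\ref{sec:overview} explains the exponent $1/4$, and Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:directsum} shows that each message carries little information about a typical coordinate. Section~\ref{sec:onebit} shows that $\AND_k$ cannot be computed with few such messages. Section~\ref{sec:cc} completes the lower bound, and Section~\ref{sec:upper} gives the protocol.

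\section{Overview: How Hard is Quantum Set Disjointness?}\label{sec:overview}

View the input as a $k\times n$ matrix with one row per player. A column is \emph{full} if all its entries are $1$. The task is to detect a full column.

\paragraph{Sharing a pass over the players.}
Split the columns into $s\le k$ groups and search the groups in parallel, for $\sqrt{n/s}$ iterations. Normally this gains nothing, because every iteration asks every player about every group. Suppose, however, that the coordinator has stored next to each column a suitable state that depends on the position of its first zero. We show that a search in a group with no full column then needs to consult only the player holding that zero. All $s$ searches can therefore share one pass, of cost about $k$. Storing the states costs about $k\sqrt s$, once. The total is $k\sqrt s+k\sqrt{n/s}$, and we take $s=\min\{k,\sqrt n\}$. Adaptivity is needed only to learn which players hold many first zeros, so as to give them more bandwidth.

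\paragraph{Choosing the notion of information.}
For the lower bound, suppose that a typical player $i$ is contacted $r$ times, and look at a typical column. Each message carries $O(1/n)$ information about $i$'s bit in the easy mode, and $O(1/n)$ information about the switch. We deduce that player $i$ can \emph{erase} its zero. That is, one local operator turns the state on the column with zeros at $i$ and $z$ into the state on the column with a zero at $z$ alone, with error $O(r/\sqrt n)$. This operator is defined from the easy mode, so it does not depend on $z$.

\paragraph{Reaching the full column.}
While player $z$ is not contacted, the run with a zero at $z$ evolves exactly like the run on the full column. Cut time into $O(r)$ windows of $\Theta(k)$ steps, and in each window follow a player who is not contacted. At a window boundary we pass from one such player to the next through the column with both zeros, at a price of $O(r/\sqrt n)$. The total error $O(r^2/\sqrt n)$ must be at least a constant, so $r=\Omega(n^{1/4})$.

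For this to work, the erasing operators of consecutive players must commute. Each operator needs access to some of the registers that purify the other columns. We therefore split the players into two teams, giving one team the columns to the left of the embedded one and the other team the columns to its right.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Player $i$ holds $X^i\in\{0,1\}^n$, and $X_j\in\{0,1\}^k$ is column $j$. As in~\cite{BEOPV}, $\bar e_z$ is the column whose only zero is at $z$, and $\bar e_{i,z}$ has zeros exactly at $i$ and $z$. Registers are written in sans-serif and have finite dimension. The notation $\widetilde O$ hides factors polylogarithmic in $nk$.

\paragraph{Model of computation.}
The coordinator has no input and holds a register $\rg W$, which contains a message qubit $\rg Q$. Player $i$ holds a register $\rg P_i$. The initial state is an arbitrary pure state that does not depend on the input.

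A protocol is a sequence of \emph{steps}. The \emph{history} $h\in[k]^t$ lists the players contacted in the first $t$ steps. Given $h$, the coordinator performs a measurement $\{E_{h,i}\}_{i\in[k]}$ on $\rg W$, where $\sum_iE_{h,i}^\dagger E_{h,i}=I$. On outcome $i$ it sends $\rg Q$ to player $i$, who applies a unitary $U_i(X^i)$ to $\rg P_i\rg Q$ and returns $\rg Q$. After $S$ steps the coordinator measures a projector $F_h$ on $\rg W$, and on success outputs ``intersecting''. We write $c_i(h)$ for the number of occurrences of $i$ in $h$.

This form loses only a constant factor in communication. Longer messages are sent one qubit at a time, players keep counters in their registers, other measurements are deferred, and short runs are padded. As in the classical model, there is no global clock through which silence could carry information.

Each history $h$ determines an unnormalized state $\psi_h$, whose squared norm is the probability of $h$. A fixed continuation of $h$ acts on this state by a linear operator $V$. Summing over all continuations of a given length,
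\begin{equation}\label{eq:kraus}
\sum V^\dagger V=I .
\end{equation}

\paragraph{Communication complexity.}
The cost of a protocol is $S$. We let $\QCC(f)$ be the least cost of a protocol that computes $f$ with error at most $1/3$ on every input. By repetition, we may assume error $\delta=1/100$ in lower bounds.

\paragraph{The hard distribution.}
Let $m=\lfloor (k-1)/2\rfloor$. The \emph{teams} are $T_0=\{1,\ldots,m\}$ and $T_1=\{m+1,\ldots,2m\}$. The distribution $\xi$ of $(\mathbf X,\mathbf M,\mathbf Z)$ is as follows. Choose $\mathbf Z$ uniformly from $[2m]$, and independently let $\mathbf M=0$ with probability $2/3$ and $\mathbf M=1$ otherwise.
\begin{itemize}
\item If $\mathbf M=0$ (easy mode), the team members get independent uniform bits, and the remaining one or two players get $0$.
\item If $\mathbf M=1$ (hard mode), $\mathbf X=\bar e_{\mathbf Z}$.
\end{itemize}
This is the distribution of~\cite{BEOPV}, changed slightly so that the column is never full.

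\paragraph{Information theory.}
Entropies are in nats. We use the following standard facts~\cite{Wilde}. Conditional mutual information $\MI(\rg R;\rg C\mid\rg B)$ is nonnegative, is at most $2\ln\dim\rg C$, and obeys the chain rule. It does not increase under a channel on $\rg R$, and is invariant under an isometry on any one of its arguments. Conditioning on a classical variable amounts to averaging over its values. For a pure state on $\rg{RABC}$,
\begin{equation}\label{eq:dual}
\MI(\rg R;\rg C\mid\rg B)=\MI(\rg R;\rg C\mid\rg A).
\end{equation}

\paragraph{Information cost.}
In a \emph{two-bit protocol}, Alice has a bit $a$, Bob has a bit $b$, and they share a fixed pure state. Each applies local unitaries that may depend on his or her bit, and they send registers to each other in a fixed order. We write $\varphi^{ab}$ for the current state.

\begin{definition}
Consider message $e$ of a two-bit protocol. Let $\rg C$ be the message, and let $\rg A$ and $\rg B$ be the other registers of Alice and of Bob at that moment. The \emph{switched costs} of the message are
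\[
\alpha_e=\MI(\mathbf a;\rg C\mid\rg B)\ \text{ with $b=0$},\qquad
\beta_e=\MI(\mathbf b;\rg C\mid\rg A)\ \text{ with $a=0$},
\]
where $\mathbf a$ and $\mathbf b$ are uniform classical bits. Both are defined whichever way the message travels.
\end{definition}

\section{Direct Sum Theorem}\label{sec:directsum}

In this section and the next, $k\ge9$ and $\Pi$ is a protocol for $\disj_{n,k}$ with error $\delta$. We purify column $\ell$ of the input as
\[
\ket{\xi}=\sum_{x,\mu,z}\sqrt{\xi(x,\mu,z)}\;\ket{x,\mu,z}_{\rg R_\ell}\otimes\bigotimes_{i=1}^k\ket{x^i}_{\rg I^i_\ell}.
\]
Player $i$ holds $\rg I^i_\ell$ and uses it only as a control. The protocol never acts on $\rg R_\ell$.

For $j\in[n]$ and $u\in\{0,1\}^k$, run $\Pi$ with column $j$ hard-wired to $u$ and every other column in the state $\ket\xi$. Let $\psi^j_h(u)$ be the resulting state on history $h$. The other columns are never full, so this computes $\AND_k(u)$ with error $\delta$.

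\begin{definition}
Given $j$, the \emph{territory} of a team member $i$ consists of $\rg P_i$, the registers $\rg I^i_\ell$ for $\ell\ne j$, and either $\rg R_{<j}$ (if $i\in T_0$) or $\rg R_{>j}$ (if $i\in T_1$).
\end{definition}

Members of opposite teams have disjoint territories. A step that does not contact $i$ acts trivially on the territory of $i$.

\paragraph{Isolating one player.}
Fix $i\in T_\tau$, a time $t\le S$ and an integer $r\ge1$. Alice plays player $i$. Bob plays all the other participants and records the history coherently. They proceed for $r$ rounds.
\begin{enumerate}
\item Bob continues the simulation until $i$ is selected or $t$ steps are complete.
\item He sends $\rg Q$ and a flag qubit that says whether $i$ was selected.
\item Alice applies $U_i$ if the flag is set, and returns both qubits.
\end{enumerate}
After the last round, Bob continues until $t$ steps are complete or $i$ is selected again, and then stops.

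Bob's decisions are controlled by the recorded history, so with ancillas his operations are unitary. There are $2r$ messages of two qubits each. For $h\in[k]^t$ with $c_i(h)\le r$, the component of the final state with record $h$ is $\psi_h$, tensored with a basis state of Bob's bookkeeping registers that depends only on $h$.

For $j\in[n]$ and $z\in T_{1-\tau}$ we turn this into a two-bit protocol $\Sigma_{j,z}$. The columns other than $j$ are in the state $\ket\xi$. Alice holds the territory of $i$, and Bob holds everything else. Alice uses $1-a$ as her entry in column $j$. Bob begins by preparing a register $\rg Y$ with the other entries of that column, and afterwards uses it as a control:
\begin{itemize}
\item if $b=0$, then $\rg Y$ is the uniform superposition of their easy-mode values;
\item if $b=1$, then $\rg Y$ holds their values in $\bar e_z$.
\end{itemize}
Thus $\varphi^{01}$ is the run on $\bar e_z$ and $\varphi^{11}$ is the run on $\bar e_{i,z}$. The states $\varphi^{00}$ and $\varphi^{10}$ do not depend on $z$. Let $\alpha_e(j)$ and $\beta_e(j,z)$ be the switched costs of $\Sigma_{j,z}$.

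\begin{theorem}\label{thm:directsum}
For every message $e\in[2r]$,
\[
\sum_{j=1}^n\Big(\alpha_e(j)+\frac1m\sum_{z\in T_{1-\tau}}\beta_e(j,z)\Big)\le13 .
\]
\end{theorem}

\begin{proof}
Let $i\in T_0$; for $T_1$, reverse the order of the columns. Run the two-party simulation with \emph{all} $n$ columns in the state $\ket\xi$, and stop at message $e$. The state is pure on $\rg R_1\cdots\rg R_n\rg{ABC}$, where $\rg A$ and $\rg B$ contain the input registers but no reference registers. By~\eqref{eq:dual} we may define
\[
\gamma_j=\MI(\rg R_j;\rg C\mid\rg B\rg R_{>j})=\MI(\rg R_j;\rg C\mid\rg A\rg R_{<j}).
\]
The chain rule gives $\sum_j\gamma_j=\MI(\rg R_1\cdots\rg R_n;\rg C\mid\rg B)\le2\ln4$.

Measure the parts of $\rg R_j$ that hold $\mathbf X^i_j$, $\mathbf M_j$ and $\mathbf Z_j$. Let $\rg R'$ be the unmeasured part, which holds a copy of the other players' entries. By data processing and the chain rule,
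\[
\gamma_j\ge\MI(\mathbf X^i_j;\rg C\mid\rg B\rg R_{>j}\rg R'\,\mathbf M_j\mathbf Z_j).
\]
Condition on $\mathbf M_j=0$ and on any value of $\mathbf Z_j$. Then $\mathbf X^i_j$ is uniform. The register $\rg R'$ and Bob's input registers for column $j$ hold two coherent copies of $\rg Y$, which is the same as one copy up to an isometry on the conditioning system. Hence $\gamma_j\ge\frac23\alpha_e(j)$.

Now use the second expression for $\gamma_j$, and discard $\rg R'$. This gives
\[
\gamma_j\ge\MI(\mathbf M_j;\rg C\mid\rg A\rg R_{<j}\,\mathbf X^i_j\mathbf Z_j).
\]
For $z\in T_1$, the event $\{\mathbf X^i_j=1,\ \mathbf Z_j=z\}$ has probability $1/(3m)$, and $\mathbf M_j$ is uniform given this event. Given also $\mathbf M_j=b$, the state of $\rg A\rg R_{<j}\rg C$ is that of Alice's registers and the message in $\Sigma_{j,z}$ on input $(0,b)$, apart from one fixed input bit. Hence $\gamma_j\ge\frac1{3m}\sum_{z\in T_1}\beta_e(j,z)$.

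The sum in the statement is therefore at most $(\frac32+3)\cdot2\ln4<13$.
\end{proof}

\section{The Complexity of One-Bit AND}\label{sec:onebit}

\subsection{Structural Properties of Quantum Protocols}

Classical transcripts factor over the players, which lets one change the inputs of two players independently. Our substitute is a local operator that tries to turn one state into another, and that changes little when a message moves.

\begin{lemma}[Local transition operators]\label{lem:local}
To every pair of unit vectors $\varphi_0,\varphi_1$ on a bipartite system $\rg{AB}$ one can assign an operator $\Gamma_{\rg A}(\varphi_0,\varphi_1)$ on $\rg A$ such that:
\begin{enumerate}
\item[(a)] $\|\Gamma_{\rg A}(\varphi_0,\varphi_1)\|\le5/2$.
\item[(b)] $\Gamma_{\rg A}(\varphi_0,\varphi_0)\varphi_0=\varphi_0$.
\item[(c)] For unitaries $U_0,U_1$ on $\rg A$ and $V$ on $\rg B$,
\[
\Gamma_{\rg A}\big((U_0\otimes V)\varphi_0,(U_1\otimes V)\varphi_1\big)=U_1\Gamma_{\rg A}(\varphi_0,\varphi_1)U_0^\dagger .
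\]
\item[(d)] If $\varphi_0,\varphi_1$ are states of $\rg{ACB}$, then
\[
\big\|\big(\Gamma_{\rg{AC}}(\varphi_0,\varphi_1)-\Gamma_{\rg A}(\varphi_0,\varphi_1)\big)\varphi_0\big\|^2\le50\,\MI(\mathbf s;\rg C\mid\rg B),
\]
where $\mathbf s$ is a uniform bit and the system is in the state $\varphi_{\mathbf s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a qubit $\rg S$. Let $\rho$ be the reduced state on $\rg{SA}$ of $(\ket0\varphi_0+\ket1\varphi_1)/\sqrt2$. Let $\sigma=(\rho+Z\rho Z)/2$, where $Z$ is the Pauli phase flip on $\rg S$. Then $\rho\preceq2\sigma$. For $\lambda>0$ define
\[
N_\lambda=\int_0^\infty e^{-\lambda x\rho}\,\rho\,e^{-x\sigma}\,dx,
\qquad\text{and let}\qquad
\Gamma_{\rg A}=\int_1^2(1+2\lambda)\,\bra1N_\lambda\ket0\,d\lambda .
\]
Differentiating the integrand of $N_\lambda$ shows that
\begin{equation}\label{eq:sylvester}
\lambda\rho N_\lambda+N_\lambda\sigma=\rho .
\end{equation}

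(a) Write $\rho=\rho^{1/2}G\sigma^{1/2}$ with $G=\rho^{1/2}\sigma^{-1/2}$, taking the inverse on the support. Then $\|G\|\le\sqrt2$. For unit vectors $p,p'$, Cauchy--Schwarz gives
\[
|\bra pN_\lambda\ket{p'}|\le\sqrt2\,\Big(\int_0^\infty\|\rho^{1/2}e^{-\lambda x\rho}p\|^2dx\Big)^{1/2}\Big(\int_0^\infty\|\sigma^{1/2}e^{-x\sigma}p'\|^2dx\Big)^{1/2}\le\frac1{\sqrt{2\lambda}} .
\]
Finally, $(1+2\lambda)/\sqrt{2\lambda}\le5/2$ on $[1,2]$.

(b) Here $\rho=\proj+\otimes\rho_0$ and $\sigma=\frac12I\otimes\rho_0$, where $\rho_0$ is the reduced state of $\varphi_0$. If $P$ projects onto the support of $\rho_0$, then $N_\lambda=\proj+\otimes P/(\lambda+\frac12)$. So $\Gamma_{\rg A}=P$.

(c) The operators $\rho$, $\sigma$ and $N_\lambda$ are all conjugated by $\proj0\otimes U_0+\proj1\otimes U_1$.

(d) Consider the functional
\[
\Phi_\lambda(N)=2\,\mathrm{Re}\tr(\rho N)-\lambda\tr(N^\dagger\rho N)-\tr(N\sigma N^\dagger).
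\]
By~\eqref{eq:sylvester}, $f_\lambda:=\Phi_\lambda(N_\lambda)=\tr(\rho N_\lambda)$, and for every $\Delta$,
\begin{equation}\label{eq:square}
f_\lambda-\Phi_\lambda(N_\lambda-\Delta)=\lambda\tr(\Delta^\dagger\rho\Delta)+\tr(\Delta\sigma\Delta^\dagger).
\end{equation}
Take spectral decompositions $\rho=\sum_p\rho_p\proj p$ and $\sigma=\sum_q\sigma_q\proj q$ over the positive eigenvalues. Then $f_\lambda=\sum_{p,q}|\ip pq|^2\rho_p^2/(\lambda\rho_p+\sigma_q)$. Integrating term by term,
\[
\int_0^\infty\Big(f_\lambda-\frac1{1+\lambda}\Big)d\lambda=\sum_{p,q}|\ip pq|^2\rho_p\ln\frac{\rho_p}{\sigma_q}=H(\sigma)-H(\rho).
\]
The last equality holds because $\sigma$ is a pinching of $\rho$. If $\rg D$ is the complement of $\rg A$, purity gives $H(\rho)=H(\rg D)$ and $H(\sigma)=\ln2+H(\rg D\mid\mathbf s)$. So the integral equals $\ln2-\MI(\mathbf s;\rg D)$.

Apply this to $\rg A$ and to $\rg{AC}$, marking the objects for $\rg{AC}$ with a prime. Subtracting,
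\begin{equation}\label{eq:gap}
\int_0^\infty(f'_\lambda-f_\lambda)\,d\lambda=\MI(\mathbf s;\rg{BC})-\MI(\mathbf s;\rg B)=\MI(\mathbf s;\rg C\mid\rg B).
\end{equation}
Since $\rho$ and $\sigma$ are partial traces of $\rho'$ and $\sigma'$, we have $\Phi'_\lambda(N_\lambda\otimes I_{\rg C})=f_\lambda$. Put $\Delta_\lambda=N'_\lambda-N_\lambda\otimes I_{\rg C}$. By~\eqref{eq:square},
\[
f'_\lambda-f_\lambda\ge\tr(\Delta_\lambda\sigma'\Delta_\lambda^\dagger)\ge\tfrac12\big\|\bra1\Delta_\lambda\ket0\,\varphi_0\big\|^2\ge0 .
\]
Therefore $\|(\Gamma_{\rg{AC}}-\Gamma_{\rg A})\varphi_0\|^2\le25\int_1^2\|\bra1\Delta_\lambda\ket0\varphi_0\|^2d\lambda\le50\int_1^2(f'_\lambda-f_\lambda)\,d\lambda$, and~\eqref{eq:gap} finishes the proof.
\end{proof}

The next lemma plays the role of the diagonal lemma in~\cite{BEOPV}. An operator built for $b=0$ also works for $b=1$.

\begin{lemma}[Quantum Diagonal Lemma]\label{lem:diag}
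At the end of a two-bit protocol, let $\rg A$ be Alice's registers and let $K=\Gamma_{\rg A}(\varphi^{10},\varphi^{00})$. Then
\[
\|K\varphi^{11}-\varphi^{01}\|=O\Big(\sum_e\big(\sqrt{\alpha_e}+\sqrt{\beta_e}\big)\Big).
\]
\end{lemma}

\begin{proof}
At every moment of the protocol define
\[
G=\Gamma_{\mathrm{Alice}}(\varphi^{00},\varphi^{10}),\qquad
K=\Gamma_{\mathrm{Alice}}(\varphi^{10},\varphi^{00}),\qquad
L=\Gamma_{\mathrm{Bob}}(\varphi^{00},\varphi^{01}),
\]
each on the registers that the party currently holds. We follow four error vectors:
\[
d_1=G\varphi^{00}-\varphi^{10},\quad d_2=K\varphi^{10}-\varphi^{00},\quad d_3=L\varphi^{00}-\varphi^{01},\quad d_4=GL\varphi^{00}-\varphi^{11}.
\]
Initially all four vanish, by part (b) of Lemma~\ref{lem:local}.

Suppose Alice applies $U_a$. By (c), $G$ becomes $U_1GU_0^\dagger$, $K$ becomes $U_0KU_1^\dagger$, and $L$ is unchanged. So $d_1,d_4$ are multiplied by $U_1$, and $d_2,d_3$ by $U_0$. If Bob applies $V_b$, then in the same way $d_1,d_2$ are multiplied by $V_0$, and $d_3,d_4$ by $V_1$. Local operations thus preserve all four norms.

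Suppose message $e$ moves the register $\rg C$, in either direction, and let $\rg A,\rg B$ be the parties' other registers. By (d), $d_1$ and $d_2$ change by at most $\sqrt{50\alpha_e}$, and $d_3$ by at most $\sqrt{50\beta_e}$. Operators on disjoint registers commute, so
\[
G_{\rg{AC}}L_{\rg B}-G_{\rg A}L_{\rg{BC}}=L_{\rg B}(G_{\rg{AC}}-G_{\rg A})-G_{\rg A}(L_{\rg{BC}}-L_{\rg B}).
\]
By (a) and (d), $d_4$ changes by at most $\frac52(\sqrt{50\alpha_e}+\sqrt{50\beta_e})$.

At the end $L$ commutes with $K$ and $G$, which gives $K\varphi^{11}-\varphi^{01}=d_3+Ld_2+LKd_1-Kd_4$. The claim follows from (a).
\end{proof}

\subsection{Step I: erasing a zero.}

\begin{lemma}\label{lem:erase}
Fix $r\ge1$. For every $i\in T_\tau$, $t\le S$ and $j\in[n]$ there is an operator $K^{i,j}_t$ on the territory of $i$, of norm at most $5/2$, such that $K^{i,j}_0=I$ and
\[
\E_{j\in[n]}\ \E_{z\in T_{1-\tau}}\ \sum_{\substack{h\in[k]^t\\ c_i(h)\le r}}\big\|K^{i,j}_t\psi^j_h(\bar e_{i,z})-\psi^j_h(\bar e_z)\big\|^2=O(r^2/n).
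\]
\end{lemma}

\begin{proof}
For $t=0$ the two states are equal. For $t>0$, let $K^{i,j}_t$ be the operator of Lemma~\ref{lem:diag} for $\Sigma_{j,z}$. It is determined by $\varphi^{10}$ and $\varphi^{00}$, so it does not depend on $z$. At the end Alice holds exactly the territory of $i$.

The operator commutes with projections onto Bob's recorded history, so the inner sum is at most $\|K^{i,j}_t\varphi^{11}-\varphi^{01}\|^2$. By Lemma~\ref{lem:diag} and Cauchy--Schwarz, this is $O(r)\sum_{e=1}^{2r}(\alpha_e(j)+\beta_e(j,z))$. Now average over $j$ and $z$ and apply Theorem~\ref{thm:directsum}.
\end{proof}

\subsection{Step II: following a silent player.}

\begin{theorem}\label{thm:quarter}
For $k\ge9$, $\QCC(\disj_{n,k})=\Omega(kn^{1/4})$.
\end{theorem}

\begin{proof}
Let $\Pi$ have cost $S$. Put $g=\lfloor m/4\rfloor\ge1$ and $w=\lceil S/g\rceil$. Pad $\Pi$ to $wg$ steps and divide them into $w$ \emph{windows} of $g$ steps. Apply Lemma~\ref{lem:erase} with $r=w$.

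Given a complete history $h$, call player $i$ \emph{available} for window $v$ if $i\in T_{v\bmod2}$, $c_i(h)\le w$, and $i$ is not contacted during window $v$. Fewer than $g$ players have $c_i(h)>w$, and at most $g$ are contacted in a window. So at least $m/2$ players are available. Choose $z_v$ uniformly among them, independently for each $v$. For a family of vectors $\chi$ indexed by $j$, $h$ and $z_1,\ldots,z_w$, define the norm
\[
\tn{\chi}^2=\E_{j}\sum_h\ \E_{z_1,\ldots,z_w}\|\chi\|^2 .
\]

We now drop $j$ and $h$ from the notation. Let $\psi_v(u)$ be the state after window $v$ when column $j$ is $u$, and let $V_v(u)$ be the operator applied during that window. Let $V_{>v}=V_w(1^k)\cdots V_{v+1}(1^k)$ and $K^i_v=K^{i,j}_{vg}$. We will use the following observation:
\begin{itemize}
\item[($*$)] If $i$ is not contacted in window $v$, then $V_v(u)$ does not depend on $u^i$, and it commutes with every operator on the territory of $i$.
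\end{itemize}
For $v=1,\ldots,w$ define
\[
\chi_v=V_{>v}\,K^{z_v}_{v-1}\,\psi_v(\bar e_{z_v}).
\]

\emph{The two ends are far apart.} By ($*$), $\chi_1=\psi_w(1^k)$, so correctness gives $\tn{F_h\chi_1}^2\ge1-\delta$. On the other hand, $\chi_w=K^{z_w}_{w-1}\psi_w(\bar e_{z_w})$. The projector $F_h$ commutes with $K^{z_w}_{w-1}$, and each of the $m$ possible values of $z_w$ has probability at most $2/m$. Correctness on the columns $\bar e_z$ gives $\tn{F_h\chi_w}^2\le(5/2)^2\cdot2\delta$. With $\delta=1/100$,
\begin{equation}\label{eq:far}
\tn{\chi_1-\chi_w}\ge\sqrt{0.99}-\sqrt{0.125}>1/2 .
\end{equation}

\emph{Consecutive terms are close.} Let $1\le v<w$, $z=z_v$ and $i=z_{v+1}$. These players are on opposite teams, so their operators commute. By ($*$) for window $v+1$,
\[
\chi_{v+1}=V_{>v}\,K^i_v\,\psi_v(\bar e_i).
\]
Write $d^{i,z}_v=K^i_v\psi_v(\bar e_{i,z})-\psi_v(\bar e_z)$ for the error in Lemma~\ref{lem:erase}. By ($*$) for window $v$,
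\[
K^z_{v-1}\psi_v(\bar e_{i,z})=V_v(\bar e_i)K^z_{v-1}\psi_{v-1}(\bar e_{i,z})=\psi_v(\bar e_i)+V_v(\bar e_i)\,d^{z,i}_{v-1}.
\]
Substitute $\psi_v(\bar e_z)=K^i_v\psi_v(\bar e_{i,z})-d^{i,z}_v$ into $\chi_v$ and commute the two operators. This yields
\begin{equation}\label{eq:diff}
\chi_v-\chi_{v+1}=V_{>v}K^i_v\,V_v(\bar e_i)\,d^{z,i}_{v-1}-V_{>v}K^z_{v-1}\,d^{i,z}_v .
\end{equation}

Consider the second term. Given $h$, each pair $(i,z)$ has probability at most $4/m^2$, and it can occur only if the prefix $h'$ of length $vg$ has $c_i(h')\le w$. Keep only this condition, and sum over the later windows using~\eqref{eq:kraus}:
\[
\tn{V_{>v}K^z_{v-1}d^{i,z}_v}^2\le\frac4{m^2}\cdot\frac{25}4\;\E_j\sum_{i,z}\ \sum_{h':\,c_i(h')\le w}\|d^{i,z}_v\|^2=O(w^2/n).
\]
Here $i$ and $z$ range over their teams, and the last step is Lemma~\ref{lem:erase}.

For the first term of~\eqref{eq:diff}, keep only the condition that $z$ is contacted at most $w$ times in the first $v-1$ windows. Sum over the windows after $v$, bound $\|K^i_v\|$ by $5/2$, and then sum over window $v$, again using~\eqref{eq:kraus}. Lemma~\ref{lem:erase} gives the same bound. Hence $\tn{\chi_v-\chi_{v+1}}=O(w/\sqrt n)$.

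By~\eqref{eq:far} and the triangle inequality, $1/2\le(w-1)\cdot O(w/\sqrt n)$. So $w\ge2$ and $w=\Omega(n^{1/4})$, and therefore $S>(w-1)g=\Omega(kn^{1/4})$.
\end{proof}

\section{Communication Complexity of Set Disjointness}\label{sec:cc}

The other term in the lower bound comes from the two-party problem.

\begin{fact}[Razborov~\cite{Raz}]\label{fact:raz}
Two-party Set Disjointness on $n$ elements requires $\Omega(\sqrt n)$ qubits of communication at error $1/3$, even with prior entanglement.
\end{fact}

\begin{lemma}\label{lem:sqrt}
If $k\ge2$ and $n/k$ exceeds a sufficiently large constant, then $\QCC(\disj_{n,k})=\Omega(\sqrt{nk})$.
\end{lemma}

\begin{proof}
Take a protocol with cost $S$ and error $\delta$. Form $k-1$ blocks of $n'=\lfloor n/(k-1)\rfloor$ columns, and set any remaining columns to zero. In block $i$, player $i$ holds a string $A_i$, player $k$ holds $B_i$, and everyone else holds ones.

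Let $\mu$ be any distribution on two-party instances of size $n'$, and let $\mu_0$ be $\mu$ conditioned on disjointness. (If that event has probability zero, a constant answer is correct under $\mu$.) When all the pairs $(A_i,B_i)$ are drawn independently from $\mu_0$, some player $i<k$ is contacted at most $S/(k-1)$ times in expectation.

Alice and Bob place their instance in block $i$. Alice plays player $i$. Bob plays everyone else and samples the other blocks from $\mu_0$. If player $i$ is about to be contacted more than $10S/(k-1)$ times, they stop and answer ``intersecting''. By Markov's inequality, the error under $\mu$ is at most $\delta+1/10$.

Since $\mu$ was arbitrary, the minimax theorem gives a protocol with shared randomness, worst-case error at most $1/3$, and cost $O(S/k+1)$. By Fact~\ref{fact:raz}, $S=\Omega(k\sqrt{n'})=\Omega(\sqrt{nk})$.
\end{proof}

If $n/k$ is bounded, then $\sqrt{nk}=O(k)$. If $k\le8$, then $kn^{1/4}=O(\sqrt{nk})$. If both hold, the claimed bound is a constant. So Theorem~\ref{thm:quarter} and Lemma~\ref{lem:sqrt} together prove the lower bound in Theorem~\ref{thm:main}.

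\section{A Matching Protocol}\label{sec:upper}

A \emph{query} to player $i$ is the unitary $\ket{j,b}\mapsto\ket{j,b\oplus X^i_j}$, where we allow a null index $j=0$ with $X^i_0=0$. It takes $O(\log(n+1))$ steps, so it suffices to count queries.

Let $s=\min\{k,\lceil\sqrt n\rceil\}$, and let $L=\lceil c\log_2(nk)\rceil$ for a sufficiently large constant $c$. The \emph{leader} $z(j)$ of column $j$ is the first player with a zero in it. If the column is full, we set $z(j)=k$.

\begin{fact}\label{fact:search}
For a string of length $p$ and any $b\ge1$, there is an algorithm with a fixed number $O(\sqrt{pb})$ of queries that outputs only positions of ones, and outputs all of them with certainty if there are at most $b$. Whether there is a one can be decided with error $e^{-L}$ using $O(L\sqrt p)$ queries.
\end{fact}

The second statement is repeated Grover search. The first is also standard~\cite{BCWZ,GW}. If there are exactly $t$ ones, exact search finds one with certainty in $O(\sqrt{p/t})$ queries~\cite{BHMT}. Run it for $t=\min\{b,p\},\ldots,1$, checking each answer and crossing it out if it is a one. After round $t$, fewer than $t$ ones remain.

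\subsection{Step I: allocating bandwidth.}

Given \emph{budgets} $b_1,\ldots,b_k\ge1$, call an $s$-tuple of columns \emph{balanced} if each player $i$ leads at most $b_i$ of its entries. The budgets are \emph{good} if $s$ independent uniform columns are unbalanced with probability at most $k2^{-L}$.

\begin{lemma}\label{lem:budget}
With $\widetilde O(k\sqrt s)$ queries, the coordinator can either report an intersection or output budgets with $\sum_ib_i=O(kL)$. With probability at least $9/10$, the report is correct or the budgets are good, and moreover an intersection is reported if there are at least $n/(2s)$ full columns.
\end{lemma}

\begin{proof}
Sample $p=sL$ independent uniform columns, and let $n_i$ be the number of them led by $i$. Visit the players in order. At player $i$, use Fact~\ref{fact:search} with $b=1,2,4,\ldots$ to find the unassigned samples in which $i$ has a zero, and assign them to $i$. After each value of $b$, test whether any such sample remains, and move on when none does. If a sample is still unassigned at the end, report an intersection.

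If no test errs, this finds every leader or a full column, at cost
\[
\sum_i\widetilde O\big(\sqrt{p(n_i+1)}\big)=\widetilde O\big(\sqrt{pk(p+k)}\big)=\widetilde O(k\sqrt s).
\]
We abort, with all budgets equal to $1$, if this cost is exceeded. If there are at least $n/(2s)$ full columns, the sample misses all of them with probability at most $e^{-L/2}$.

If no intersection is reported, set $b_i=\lceil12n_i/L\rceil+6+L$, using the computed counts. Then $\sum_ib_i=O(kL)$. Let $\mu_i$ be $s$ times the fraction of all columns led by $i$. By a Chernoff bound, $\mu_i\le1+2n_i/L$ for every $i$, except with probability $ke^{-L/8}$. In that case $b_i\ge6\mu_i+L$. A binomial variable with mean $\mu_i$ then exceeds $b_i$ with probability at most $2^{-b_i}\le2^{-L}$, so the budgets are good. For large $c$, the failure probabilities add up to less than $1/10$.
\end{proof}

This is the only place where the pattern of communication depends on the input.

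\subsection{Step II: a search that consults only the leader.}

\begin{lemma}\label{lem:vectors}
There are a number $1\le\Lambda=O(\log k)$ and unit vectors $y,q_1,\ldots,q_k,v_1,\ldots,v_k\in\mathbb C^k$ such that:
\begin{enumerate}
\item[(a)] $\ip y{v_z}=1/\Lambda$ for all $z$;
\item[(b)] $\ip{q_i}{v_z}=0$ whenever $i\ne z$;
\item[(c)] $(I-2\proj{q_k})\cdots(I-2\proj{q_1})\,y=-y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $f:\mathbb Z\to\{\pm1\}$ by $f(d)=1$ for $1\le d\le k$ and $f(d+k)=-f(d)$. Then $f(d)=\sum_\omega c_\omega\omega^d$, where $\omega$ ranges over the $k$ roots of $\omega^k=-1$ and $c_\omega=\frac1k\sum_{d=1}^k\omega^{-d}$. We have $|c_\omega|=2/(k|1-\omega|)$, so $\Lambda:=\sum_\omega|c_\omega|=O(\log k)$. Define unit vectors
\[
y_t=\sum_\omega\sqrt{\frac{|c_\omega|}\Lambda}\;\omega^t\ket\omega\quad(0\le t\le k),\qquad
v_z=\sum_\omega\frac{c_\omega}{\sqrt{\Lambda|c_\omega|}}\;\omega^z\ket\omega .
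\]
Then $\ip{y_t}{v_z}=f(z-t)/\Lambda$ and $y_k=-y_0$. Let $y=y_0$, and let $q_i$ be $y_i-y_{i-1}$, normalized.

Part (a) is immediate. For $i\ne z$ we have $f(z-i)=f(z-i+1)$, which gives (b). The inner product $\ip{y_{i-1}}{y_i}$ is real, because $|c_\omega|=|c_{\bar\omega}|$. So $I-2\proj{q_i}$ maps $y_{i-1}$ to $y_i$, which gives (c).
\end{proof}

Consider a list of columns $j_1,\ldots,j_N$. On $\mathbb C^N\otimes\mathbb C^k$, with $\ket\pi=N^{-1/2}\sum_a\ket a$, define
\begin{align*}
\Psi&=\frac1{\sqrt N}\sum_{a=1}^N\ket a\otimes v_{z(j_a)}, &
O_i&=\sum_{a=1}^N\proj a\otimes\big(I-2X^i_{j_a}\proj{q_i}\big),\\
D&=I-2\,(I-\proj\pi)\otimes\proj y, &
U&=DO_k\cdots O_1 .
\end{align*}

\begin{lemma}\label{lem:walk}
If the list has no full column, then $D$ and every $O_i$ fix $\Psi$. If it has a full column and $T=\lceil2\Lambda\sqrt N\rceil$, then
\[
\frac1T\sum_{t=0}^{T-1}\|\Psi-U^t\Psi\|^2\ge\frac1{4\Lambda^2}.
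\]
\end{lemma}

\begin{proof}
Let $u=\ket\pi\otimes y$. By part (a) of Lemma~\ref{lem:vectors}, $(I\otimes\proj y)\Psi=u/\Lambda$, so $D\Psi=\Psi$. If $j_a$ is not full, then $O_i$ fixes $\ket a\otimes v_{z(j_a)}$. This follows from (b) when $i\ne z(j_a)$, and from $X^i_{j_a}=0$ when $i=z(j_a)$.

Now let $j_a$ be full, and put $x=\ket a\otimes y$. By (c), $Ux=-Dx=x-2u/\sqrt N$. Thus $u=\frac{\sqrt N}2(I-U)x$. Let $\bar U=\frac1T\sum_{t<T}U^t$. The sum $(I-U)^\dagger\bar U$ telescopes and has norm at most $2/T$, so
\[
|\bra u\bar U\ket\Psi|\le\sqrt N/T\le1/(2\Lambda).
\]
Since $\ip u\Psi=1/\Lambda$, we get $\|\Psi-\bar U\Psi\|\ge1/(2\Lambda)$. The claim follows by convexity.
\end{proof}

\subsection{Step III: running the searches together.}

An \emph{ideal trial} with parameter $N\le n/s$ is the following experiment.
\begin{enumerate}
\item Draw $s$ lists, each of $N$ independent uniform columns. Let $\Psi_\ell$ and $U_\ell$ be the state and the unitary of list $\ell$. Draw $t$ uniformly from $\{0,\ldots,T-1\}$.
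\item Prepare $\ket+\otimes\Psi_1\otimes\cdots\otimes\Psi_s$.
\item Apply $(U_1\otimes\cdots\otimes U_s)^t$, controlled on the first qubit.
\item Measure that qubit in the basis $\ket\pm$, and accept on outcome $\ket-$.
\end{enumerate}
By Lemma~\ref{lem:walk}, the trial never accepts if no list has a full column. If exactly one list $\ell$ has a full column, it accepts with probability $\E_t\|\Psi_\ell-U_\ell^t\Psi_\ell\|^2/4\ge1/(16\Lambda^2)$. Call the lists \emph{sparse} if one of these two cases holds.

\begin{lemma}\label{lem:trial}
Given budgets with $\sum_ib_i=O(kL)$, a trial can be implemented with $\widetilde O(k\sqrt s+k\sqrt{n/s})$ queries. For fixed lists, let $\epsilon$ be the absolute difference between the real and ideal acceptance probabilities. If the budgets are good, then $\E[\epsilon\cdot\mathbf 1_{\mathrm{sparse}}]\le(nk)^{-c/4}$, where the expectation is over the lists.
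\end{lemma}

\begin{proof}
For fixed lists, let $\eta$ be the probability that choosing one uniform entry from each list gives an unbalanced tuple. If the budgets are good, then $\E[\eta]\le k2^{-L}$.

\emph{Preparation.} Start with the uniform superposition over one entry from each list. For $i=1,\ldots,k-1$ in turn, run the first algorithm of Fact~\ref{fact:search} coherently, with $b=b_i$, to find the unassigned entries in which player $i$ has a zero. Assign the remaining entries to player $k$. On a balanced tuple this computes all $s$ leaders with certainty. Prepare the vectors $v_z$ controlled on the leaders, and then reverse the computation.

This procedure is exact on balanced tuples, so its error in norm is at most $2\sqrt\eta$. The number of queries is $O(\sum_i\sqrt{sb_i})=\widetilde O(k\sqrt s)$.

\emph{One iteration.} The operators $D$ need no queries. To apply $O_i$ to all the lists, work in an orthonormal basis of $\mathbb C^k$ that contains $q_i$, and call a list \emph{active} if its second register is $q_i$. The operation multiplies each basis state by $-1$ for every active list whose current column has a $1$ at player $i$.

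The coordinator reversibly writes down the current columns of the first $b_i+1$ active lists. It pads with null indices, and uses only null indices when the control qubit is $0$. It then makes $b_i+1$ queries with the answer qubit in the state $\ket-$, and erases what it wrote. This is exact on the subspace with at most $b_i+1$ active lists. An iteration takes $O(kL)$ queries, so all the iterations take $\widetilde O(k\sqrt{n/s})$.

\emph{Error.} Suppose the lists are sparse. Throughout the ideal trial, every list without a full column stays in its state $\Psi_\ell$, unentangled with the rest. By Lemma~\ref{lem:vectors}(b), such a list can be active at player $i$ only if $i$ leads its current column. The one remaining list adds at most $1$ to the count. So the ideal state always has squared norm at most $\eta$ on the subspace with more than $b_i+1$ active lists.

Each of the at most $kT$ operations therefore errs by at most $2\sqrt\eta$ on the ideal state. By the triangle inequality, the real and ideal final states are within $2(kT+1)\sqrt\eta$, and so $\epsilon\le4(kT+1)\sqrt\eta$. By Jensen's inequality, $\E[\epsilon\cdot\mathbf 1_{\mathrm{sparse}}]\le4(kT+1)\sqrt{k2^{-L}}$. Since $T=O(\sqrt n\log k)$, this is at most $(nk)^{-c/4}$ for large $c$.
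\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Run the procedure of Lemma~\ref{lem:budget}. If it does not report an intersection, run $\lceil1000\Lambda^2\rceil$ independent trials for each power of two $N\le n/s$. Answer ``intersecting'' if any trial accepts.

Assume that the first phase succeeds and outputs budgets, and let $F$ be the number of full columns. Then $F<n/(2s)$ and the budgets are good.

If $F=0$, the lists are always sparse, and each trial accepts with probability at most $(nk)^{-c/4}$. For large $c$, the probability that any trial accepts is below $1/10$.

If $F\ge1$, some power of two $N\le n/s$ satisfies $1/4<sNF/n\le1/2$. Exactly one of the $sN$ list entries is then full with probability
\[
sN\cdot\frac Fn\Big(1-\frac Fn\Big)^{sN-1}\ge\frac18 .
\]
Each trial with this $N$ accepts with probability at least $1/(128\Lambda^2)-(nk)^{-c/4}\ge1/(256\Lambda^2)$. So some trial accepts with probability above $9/10$.

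In both cases the total error is at most $1/5$. The cost is always $\widetilde O(k\sqrt s+k\sqrt{n/s})$, which for $s=\min\{k,\lceil\sqrt n\rceil\}$ is $\widetilde O(kn^{1/4}+\sqrt{nk})$.
\end{proof}

\end{document}
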